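\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathbf m}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title[Essential and canonical dimension at two primes]{Essential and canonical dimension at two primes: the Colliot-Th\'el\`ene--Karpenko--Merkurjev conjecture for generic algebras of degree $p^aq^b$}
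\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lower bounds for essential and canonical dimension are usually obtained one prime at a time. We prove sharp bounds in which the contributions of two primes add. In characteristic zero, we prove the conjecture of Colliot-Th\'el\`ene, Karpenko and Merkurjev for generic division algebras of degree $n=p^aq^b$ or $n=2p^aq^b$. This determines the canonical dimension of $\PGL_n$ for all such $n$. It was previously known for prime powers and for $n=6$. We also show that $\ed(P\times Q)=\ed(P)+\ed(Q)-1$ over $\C$ for every nontrivial $p$-group $P$ and every $q$-group $Q$ of class two with cyclic center. The method is reduction to characteristic $q$, where wild ramification makes the splittings of the $q$-primary part rigid.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and previous results}

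Scavia \cite{S26} recently disproved Duncan's conjecture that versality of a finite group action is detected on Sylow subgroups. His example rests on a group of essential dimension $3$ with cyclic Sylow subgroups. Behind the conjecture lies a general problem: how can one prove lower bounds that are invisible at every single prime? Reichstein \cite[\S5]{R10} calls such questions problems of Type~2. Most known answers concern very small dimensions and use birational classification. The Jordan property of Cremona groups gives further bounds, which are not effective \cite{R18}.

A basic problem of this kind concerns central simple algebras. The \emph{canonical dimension} $\cd(X)$ of a smooth projective geometrically integral variety $X$ is the least dimension of the image of a rational map $X\dashrightarrow X$. For a central simple algebra $A$, put $\cd(A)=\cd(\SB(A))$, where $\SB(A)$ is the Severi--Brauer variety. The canonical dimension $\cd(\PGL_n)$ over a field $k$ is the maximum of $\cd(A)$ over all algebras of degree $n$ over extensions of $k$ \cite{BeR}. For a prime factorization $n=p_1^{e_1}\cdots p_r^{e_r}$, put
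\[
c(n)=\sum_{i=1}^r(p_i^{e_i}-1).
\]
Primary decomposition shows that $\cd(A)\le c(n)$ when $\deg A=n$.

\begin{conj}[Colliot-Th\'el\`ene--Karpenko--Merkurjev {\cite[\S1]{CKM}}]
If $D$ is a central division algebra of degree $n$, then $\cd(D)=c(n)$.
\end{conj}

For prime powers $n$ this is a theorem of Karpenko; see \cite[Theorem 4.3]{K}. For $n=6$ in characteristic zero it was proved in \cite{CKM}, using the classification of rational surfaces. To my knowledge, the equality was not known for a single division algebra of any other degree. Working one prime at a time gives only $\cd(D)\ge\max_i(p_i^{e_i}-1)$.

\subsection{Results}

Call $n$ \emph{admissible} if $n=p^aq^b$ or $n=2p^aq^b$, where $p,q$ are primes and $a,b\ge0$. Every $n<60$ is admissible.

\begin{mainthm}\label{A}
Let $k$ be a field of characteristic $0$. Let $D$ be one of the following:
\begin{enumerate}
\item[(i)] the universal division algebra of degree $n$ over $k$;
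\item[(ii)] the symbol algebra $(a,b)_n$ over the rational function field $k(a,b)$, where $k$ contains a primitive $n$-th root of unity;
\item[(iii)] any central division algebra of degree $n$ over a henselian valued field with algebraically closed residue field of characteristic $0$, such as $\C((t_1))\cdots((t_N))$.
\end{enumerate}
If $n=p_1^{e_1}\cdots p_r^{e_r}$ with $r\ge2$, the primes being listed in any order, then
\begin{equation}\label{bound}
\cd(D)\ \ge\ (p_1^{e_1}-1)+(p_2^{e_2}-1)+(r-2).
\end{equation}
Consequently, if $n$ is admissible, the conjecture holds for $D$, and
\[
\cd(\PGL_n)=c(n).
\]
\end{mainthm}

For example, $\PGL_{10}$, $\PGL_{15}$, $\PGL_{30}$ and $\PGL_{72}$ have canonical dimensions $5$, $6$, $7$ and $15$. The one-prime bounds are $4$, $4$, $4$ and $8$.

Karpenko and Merkurjev \cite{KM} computed the essential dimension of finite $p$-groups. Our method gives a two-prime extension.

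\begin{mainthm}\label{B}
Let $p\neq q$ be primes. Let $P$ be any nontrivial finite $p$-group, and let $Q$ be a finite $q$-group of nilpotency class two with cyclic center. Then
\[
\ed_\C(P\times Q)=\ed_\C(P)+\ed_\C(Q)-1 .
\]
\end{mainthm}

Thus, for $a,b\ge1$, the Heisenberg group over $\Z/p^aq^b$ has essential dimension $p^a+q^b-1$, while its Sylow subgroups have essential dimensions $p^a$ and $q^b$. These exact values exceed the Sylow bound by arbitrarily large amounts.

We also obtain unconditional cases of two formulas that had been proved assuming the conjecture, by Biswas--Dhillon--Hoffmann \cite[\S7]{BDH} and by Scavia \cite[Theorem 1.1]{S20}.

\begin{maincor}\label{Cor}
Work over $\C$, and let $h$ be admissible.
\begin{enumerate}
\item[(a)] Let $C$ be a smooth projective curve of genus $g\ge2$. If $\gcd(r,d)=h$, the stack of vector bundles of rank $r$ and degree $d$ on $C$ has essential dimension $(g-1)r^2+1+c(h)$.
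\item[(b)] Let $\beta$ be a Schur root of a quiver with Euler form $\langle\ ,\ \rangle$. If $\gcd(\beta_i)=h$, the stack of representations of dimension vector $\beta$ has generic essential dimension $1-\langle\beta,\beta\rangle+c(h)$.
\end{enumerate}
\end{maincor}

We do not prove the conjecture for all algebras of admissible degree; algebras over number fields, for instance, are not covered. Nor do we determine $\cd(\PGL_n)$ for all $n$. The first remaining case is $n=60$, where the value is $8$ or $9$.

\subsection{The idea}

Let $m$ be a power of $q$. The symbol $(a,t)_m$ splits exactly when $t$ is the norm of an element $\sum_{j<m}x_ja^{j/m}$. Modulo a valuation of residue characteristic $q$, the norm equation becomes
\[
t=\sum_{j<m}x_j^m\,a^j .
\]
As long as $a$ is not a $q$-th power, this equation has \emph{at most one} solution. So, inside a suitable valued splitting field, the residue fields of all splitting subfields contain the same $m-1$ parameters. Because these parameters are fixed in advance, we may adjoin them to the ground field and then apply Karpenko's theorem to the $p$-primary part, in characteristic $q$. The two contributions add.

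Degeneration to inseparable geometry goes back to Koll\'ar's work on nonrational hypersurfaces \cite{Ko}. Related rigidity of quasilinear equations appears in Totaro's work on quadrics in characteristic two \cite{T}. Mixed characteristic was used for essential dimension in \cite{BRV}. Lemma~\ref{tame} adapts the inertia argument of Buhler and Reichstein \cite{BuR}, and we use twisting as in \cite{DR}.

\section{Preliminaries}

\subsection{Canonical and essential dimension}

See \cite{M} for background. Let $X$ be smooth, projective and geometrically integral over $F$. Then $\cd(X)$ is the least integer $d$ with the following property:
\begin{quote}
whenever $X(\Omega)\ne\emptyset$, there is a field $F\subset E\subset\Omega$ with $X(E)\ne\emptyset$ and $\trdeg_FE\le d$.
\end{quote}
For one direction take $\Omega=F(X)$; for the other apply the Lang--Nishimura lemma to a rational self-map. Hence $\cd(X)$ depends only on the class of fields over which $X$ has a point. In particular, $\cd(A)$ depends only on the Brauer class of $A$. Canonical dimension does not increase under field extension.

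The essential dimension $\ed_k(G)$ of a finite group is the least $d$ such that every $G$-torsor over an extension of $k$ descends to a subfield of transcendence degree at most $d$ over $k$. If $W$ is a faithful representation, it is also the least transcendence degree of a $G$-stable field $k\subset E\subset k(W)$ on which $G$ acts faithfully.

We use two deep theorems, both of them in positive characteristic.

\smallskip\noindent
\textbf{(K)} \cite[Theorem 4.3]{K}. \emph{Over any field, a central division algebra of prime power degree $m$ has canonical dimension $m-1$.}

\smallskip\noindent
\textbf{(KM)} \cite[Theorem 4.1]{KM}. \emph{If $k$ contains a primitive $p$-th root of unity and $P$ is a finite $p$-group, then $\ed_k(P)$ is the least dimension of a faithful representation of $P$ over $k$.}

\subsection{Valuations}

Valuations may have any rank, and subfields carry the restricted valuation. We write $\OO_E$ for the valuation ring of $E$. A bar always denotes a residue field or a reduction. We use three standard facts.

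\begin{enumerate}
\item[(V1)] For an extension of valued fields $E/F$ of finite transcendence degree, $\trdeg_{\ov F}\ov E\le\trdeg_FE$. The inequality is strict if the valuation is trivial on $F$ and nontrivial on $E$.
\item[(V2)] If $\mathcal X$ is proper over $\OO_F$, every $E$-point of $\mathcal X$ specializes canonically to an $\ov E$-point.
\item[(V3)] If $\mathcal X$ is smooth over $\OO_F$ with geometrically integral fibers, its local ring at the generic point of the closed fiber is a valuation ring of $F(\mathcal X_F)$. It has the same value group as $F$, and residue field $\ov F(\mathcal X_{\ov F})$.
\end{enumerate}
We call the valuation in (V3) the \emph{Gauss valuation}. For affine space it is the usual one, and the general case follows using \'etale coordinates.

\subsection{Symbols and twists}

From now on $k$ is algebraically closed of characteristic $0$, and $\zeta_m\in k$ is a primitive $m$-th root of unity. The symbol algebra $(a,b)_m$ has generators $y,u$ and relations $y^m=a$, $u^m=b$, $uy=\zeta_myu$.

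Let $\mm=(m_1,\dots,m_s)$ be a nonempty tuple of integers $\ge2$. Put
\[
D(\mm)=\bigotimes_{i=1}^s(a_i,b_i)_{m_i}\quad\text{over }k(a_1,b_1,\dots,a_s,b_s).
\]
This is a division algebra, being a finite-dimensional central localization of a skew polynomial domain. The same holds in characteristic prime to the $m_i$.

Let $V(\mm)=\bigotimes_ik^{m_i}$ and $\PP(\mm)=\PP(V(\mm))$. On the $i$-th factor, consider the operator $g_i=\operatorname{diag}(1,\zeta_{m_i},\dots,\zeta_{m_i}^{m_i-1})$ and the cyclic shift $h_i$. Together they generate an irreducible subgroup
\[
\Gamma(\mm)\cong\prod_i(\Z/m_i)^2\subset\PGL(V(\mm)).
\]
Every nontrivial irreducible finite abelian subgroup of a projective linear group over $k$ is conjugate to some $\Gamma(\mm)$, with all $m_i$ prime powers. Indeed, its commutator pairing is nondegenerate by Schur's lemma, and one chooses a symplectic basis.

By Kummer theory, the twists of $\End(V(\mm))$ by $\Gamma(\mm)$-torsors over $F\supset k$ are exactly the algebras $\bigotimes_i(a_i,b_i)_{m_i}$ with $a_i,b_i\in F^\times$. The corresponding twists of $\PP(\mm)$ are their Severi--Brauer varieties.

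Let a finite group $\Gamma$ act on a smooth projective irreducible $k$-variety $X$. Let $\delta(X)$ be the least dimension of the image of a $\Gamma$-equivariant rational map $X\dashrightarrow X$. Equivalently, it is the least transcendence degree of a $\Gamma$-stable field $k\subset E\subset k(X)$ admitting an equivariant $k$-morphism $\Spec E\to X$.

\begin{lemma}\label{twist}
Let $T$ be a $\Gamma$-torsor over a field $F\supset k$. Then $\cd({}^T\!X)\le\delta(X)$. Equality holds if $T=\Spec F'$, where $F'$ is a field with a $\Gamma$-invariant valuation that is trivial on $k$ and has residue field $k$.
\end{lemma}

\begin{proof}
The inequality follows by twisting an equivariant rational self-map.

For the converse, choose $F\subset E\subset F({}^T\!X)$ with ${}^T\!X(E)\neq\emptyset$ and $\trdeg_FE=\cd({}^T\!X)$. Then $E'=E\otimes_FF'$ is a subfield of $F'(X)$, stable under the diagonal action of $\Gamma$. The $E$-point is an equivariant morphism $\Spec E'\to X$. The Gauss valuation of $F'(X)$ is $\Gamma$-invariant and has residue field $k(X)$. By (V2) we obtain an equivariant morphism $\Spec\ov{E'}\to X$ with $\ov{E'}\subset k(X)$. By (V1),
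\[
\delta(X)\le\trdeg_k\ov{E'}\le\trdeg_{F'}E'=\cd({}^T\!X).\qedhere
\]
\end{proof}

The field $k(a_i^{1/m_i},b_i^{1/m_i}:1\le i\le s)$, with its lexicographic monomial valuation, satisfies the condition for equality. Therefore
\begin{equation}\label{delta}
\delta(\PP(\mm))=\cd(D(\mm)).
\end{equation}
Suppose that $\mm$ is the concatenation of tuples $\mm_1,\dots,\mm_r$ whose products are pairwise coprime. A tensor product of algebras of coprime degrees splits if and only if every factor splits. So Lemma~\ref{twist}, applied to the same torsor, also gives
\begin{equation}\label{product}
\delta(\PP(\mm))=\delta\big(\PP(\mm_1)\times\dots\times\PP(\mm_r)\big).
\end{equation}

\section{Rigidity from wild ramification}

The following proposition is the main new ingredient.

\begin{prop}\label{wild}
Let $k_1\supset k$ be a valued field of residue characteristic $q>0$. Let $m_1,\dots,m_s>1$ be powers of $q$, with product $m$. There are valued fields $k_1\subset F\subset K$ and an algebra $A=\bigotimes_i(a_i,t_i)_{m_i}$ over $F$ with the following properties.
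\begin{enumerate}
\item[(a)] $K$ is a rational function field over $k_1$ with the Gauss valuation, and $K$ splits $A$.
\item[(b)] Let $\Omega/K$ be an extension of valued fields with $\ov\Omega/\ov K$ separable. If a field $F\subset E\subset\Omega$ splits $A$, then
\begin{equation}\label{key}
\trdeg_FE\ \ge\ (m-1)+\trdeg_{\ov K}\big(\ov E\cdot\ov K\big),
\end{equation}
where the compositum is taken in $\ov\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: construction.} Let $F_0=k_1(a_1,\dots,a_s)$ with independent variables $a_i$. Let $L=F_0(y_1,\dots,y_s)$ with $y_i^{m_i}=a_i$. The Galois group of $L/F_0$ is generated by the automorphisms $\sigma_i$, where $\sigma_i$ multiplies $y_i$ by $\zeta_{m_i}$ and fixes the other $y_j$. A basis of $L/F_0$ is given by the $m$ monomials $y^I$ with $0\le I_i<m_i$. For an extension $E/F_0$, write $L_E=L\otimes_{F_0}E$.

Take new variables $c_1,\dots,c_s$, and a new variable $z_I$ for each $I\neq0$. Put $K=F_0(c_i,z_I)$, with the Gauss valuation over $k_1$ in all the variables $a_i,c_i,z_I$. Then
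\[
\ov K=\ov{F_0}(c_i,z_I),\qquad \trdeg_{\ov{F_0}}\ov K=s+m-1 .
\]

For $I\ne0$, the roots of unity $\sigma_i(y^I)/y^I$, $1\le i\le s$, generate a nontrivial cyclic $q$-group. Choose a generator $\omega_I$ of this group and integers $n_{I,i}\ge0$ with
\[
\sigma_i(y^I)=\omega_I^{\,n_{I,i}}\,y^I .
\]
For each $I\neq 0$, at least one $n_{I,i}$ is prime to $q$. Define nonzero elements of the field $L_K$ by
\begin{equation}\label{x}
x_i=c_i\prod_{I\ne0}\ \prod_{l=0}^{n_{I,i}-1}\big(1+\omega_I^{\,l}\,z_I\,y^I\big).
\end{equation}
Then
\[
x_i\,\sigma_i(x_j)=c_ic_j\prod_{I\ne0}\ \prod_{l=0}^{n_{I,i}+n_{I,j}-1}\big(1+\omega_I^{\,l}\,z_I\,y^I\big),
\]
which is symmetric in $i$ and $j$. So the $K$-linear operators $u_i=x_i\sigma_i$ on $L_K$ commute.

The operator $u_i^{m_i}$ is multiplication by an element $t_i\in L_K^\times$. It commutes with every $u_j$, so $t_i$ is fixed by every $\sigma_j$, and $t_i\in K^\times$. Put
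\[
F=F_0(t_1,\dots,t_s),\qquad A=\bigotimes_i(a_i,t_i)_{m_i}.
\]
The operators $y_i$ and $u_i$ make $L_K$ an $A_K$-module of dimension $m=\deg A$. Hence $K$ splits $A$. This proves (a).

\smallskip
\emph{Step 2: the reductions of the $x_i$ have full transcendence degree.} Write $x_i=\sum_Jx_{i,J}\,y^J$. The coordinates $x_{i,J}$ are polynomials in the variables $c,z$ with coefficients in $\OO_{F_0}$. Put
\[
\kappa=\ov{F_0}\big(\ov x_{i,J}:\text{all }i,J\big)\subset\ov K .
\]
Roots of unity of $q$-power order reduce to $1$. So, at the point where all $c_i=1$ and all $z_I=0$, formula \eqref{x} gives
\[
d\ov x_{i,0}=dc_i,\qquad d\ov x_{i,I}=n_{I,i}\,dz_I\quad(I\ne0).
\]
These differentials span the cotangent space, because for each $I\ne0$ some $n_{I,i}$ is prime to $q$. The polynomial map $(\ov x_{i,J})$ over $\ov{F_0}$ is therefore generically finite onto its image. That is, $\ov K/\kappa$ is algebraic.

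\smallskip
\emph{Step 3: coboundaries reduce to $1$.} Let $\Omega$ be as in (b), and let $\mathfrak m$ be the maximal ideal of $\OO_\Omega$. Consider the subring $\Lambda=\bigoplus_I\OO_\Omega\,y^I$ of $L_\Omega$. We have
\[
\Lambda/\mathfrak m\Lambda=\ov\Omega\otimes_{\ov{F_0}}\ov{k_1}\big(a_1^{1/m_1},\dots,a_s^{1/m_s}\big).
\]
The first factor is separable over $\ov{F_0}$ and the second is purely inseparable. So this ring is a field. Since $\Lambda$ is finite over $\OO_\Omega$, it is local with maximal ideal $\mathfrak m\Lambda$.

Dividing a nonzero $h\in L_\Omega$ by a coordinate of least valuation gives an element of $\Lambda\smallsetminus\mathfrak m\Lambda$, which is a unit of $\Lambda$. In particular, $L_\Omega$ is a field. Each $\sigma_i$ fixes $\Omega$, and acts trivially on $\Lambda/\mathfrak m\Lambda$ because $\zeta_{m_i}$ reduces to $1$. Hence
\begin{equation}\label{cob}
\sigma_i(h)/h\in1+\mathfrak m\Lambda\qquad\text{for all }h\in L_\Omega^\times .
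\end{equation}

\smallskip
\emph{Step 4: if $E$ splits $A$, then $\kappa\subset\ov E$.} The simple $A_E$-module has dimension $m$ over $E$. The subalgebra $L_E\subset A_E$ is a field of degree $m$, since it embeds in $L_\Omega$. So we may identify the simple module with $L_E$. The generator $u_i$ of $A$ acts $\sigma_i$-semilinearly, hence as $x_i'\sigma_i$ for some $x_i'\in L_E^\times$.

The tuples $(x_i)$ and $(x_i')$ now give two $A_\Omega$-module structures on $L_\Omega$. Both are simple modules over a matrix algebra, so they are isomorphic. An isomorphism is $L_\Omega$-linear, hence is multiplication by some $h\in L_\Omega^\times$. Thus
\[
x_i'=x_i\,\sigma_i(h)/h\qquad(1\le i\le s).
\]
By \eqref{cob}, $x_i'\in\Lambda$ and $x_i'\equiv x_i\pmod{\mathfrak m\Lambda}$. The coordinates of $x'_i$ therefore lie in $\OO_E$ and reduce to the $\ov x_{i,J}$. This proves $\kappa\subset\ov E$.

\smallskip
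\emph{Step 5: counting.} By Steps 2 and 4, $\ov E\cdot\ov K$ is algebraic over $\ov E$. By (V1), $\trdeg_{\ov{F_0}}\ov F\le s$, so $\trdeg_{\ov F}\ov K\ge m-1$. Using (V1) again,
\[
\trdeg_FE\ \ge\ \trdeg_{\ov F}\ov E\ =\ \trdeg_{\ov F}(\ov E\cdot\ov K)\ \ge\ (m-1)+\trdeg_{\ov K}(\ov E\cdot\ov K).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{A}}

\subsection{Two primes}

\begin{prop}\label{two}
Let $p\ne q$ be primes. Let $\mm$ be a tuple of powers of $q$ with product $m$, and let $\mm'$ be a tuple of powers of $p$ with product $m'$. Then, for the action of $\Gamma(\mm)\times\Gamma(\mm')$,
\[
\delta\big(\PP(\mm)\times\PP(\mm')\big)=(m-1)+(m'-1).
\]
In other words, every equivariant rational self-map is dominant.
\end{prop}

\begin{proof}
Extend the $q$-adic valuation of $\mathbb Q$ to $k$. Let $B=D(\mm')$, and give its center $k_1=k(a_j',b_j')$ the Gauss valuation. The $a'_j$, the $b'_j$ and $p$ are units. So the same symbols define an Azumaya algebra $\mathcal B$ over $\OO_{k_1}$. Its reduction $\ov B$ is a product of generic symbols in characteristic $q$, hence a division algebra of degree $m'$.

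Apply Proposition~\ref{wild} to $k_1$ and $\mm$, obtaining $F$, $K$ and $A$. Since $\ov K/\ov{k_1}$ is purely transcendental, $\ov B_{\ov K}$ is still a division algebra. Let $\Omega=K(\SB(B_K))$, with the Gauss valuation defined by the Severi--Brauer scheme of $\mathcal B$. Its residue field is
\[
\ov\Omega=\ov K\big(\SB(\ov B_{\ov K})\big),
\]
which is separable over $\ov K$.

The field $\Omega$ splits $A\otimes B_F$. So there is a splitting field $F\subset E\subset\Omega$ with $\trdeg_FE\le\cd(A\otimes B_F)$. Since the degrees are coprime, $E$ splits both $A$ and $B$. By (V2), $\ov E$ splits $\ov B$. Thus $\ov E\cdot\ov K$ is a splitting field of $\ov B_{\ov K}$ contained in the function field of its Severi--Brauer variety. By (K),
\[
\trdeg_{\ov K}(\ov E\cdot\ov K)\ge m'-1 .
\]
Now \eqref{key} gives $\cd(A\otimes B_F)\ge(m-1)+(m'-1)$.

The variety $\SB(A)\times\SB(B_F)$ has canonical dimension $\cd(A\otimes B_F)$, and it is a twist of $\PP(\mm)\times\PP(\mm')$. Lemma~\ref{twist} gives the required lower bound for $\delta$. The upper bound is the dimension.
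\end{proof}

\subsection{Each further prime contributes at least one}

\begin{lemma}\label{tame}
Let a finite group $\Gamma$ act on a smooth projective irreducible $k$-variety $X$. For the action of $\Gamma\times\Gamma(\mm)$, we have $\delta(X\times\PP(\mm))\ge\delta(X)+1$.
\end{lemma}

\begin{proof}
Let $k\subset E\subset k(X\times\PP(\mm))$ be a stable subfield with an equivariant morphism $\Spec E\to X\times\PP(\mm)$. Let $g=g_1\in\Gamma(\mm)$ be the first diagonal generator.

We claim that $g$ acts nontrivially on $E$. Otherwise, the closure of the image of $\Spec E$ in $\PP(\mm)$ is irreducible, $\Gamma(\mm)$-stable and pointwise fixed by $g$. It then lies in a single eigenspace of $g$. Its linear span is a proper $\Gamma(\mm)$-stable subspace, contradicting irreducibility of $V(\mm)$.

Write $k(X\times\PP(\mm))=k(X)(\xi_1,\dots,\xi_N)$, where the $\xi_j$ are the standard affine coordinates. They are eigenvectors for $g$. Take the lexicographic monomial valuation in the $\xi_j$, trivial on $k(X)$. It is invariant under $\Gamma\times\langle g\rangle$, its residue field is $k(X)$, and $g$ acts trivially on this residue field.

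If the valuation were trivial on $E$, then $E$ would embed $g$-equivariantly in $k(X)$, contradicting the claim. So $\trdeg_k\ov E\le\trdeg_kE-1$ by (V1). The field $\ov E\subset k(X)$ is $\Gamma$-stable, and by (V2) there is a $\Gamma$-equivariant morphism $\Spec\ov E\to X$. Hence $\delta(X)\le\trdeg_kE-1$.
\end{proof}

Let $V$ be an irreducible projective representation of a finite abelian group, of dimension $p_1^{e_1}\cdots p_r^{e_r}$ with $r\ge2$. Its image is some $\Gamma(\mm)$ with prime power entries. Group these entries by prime. Equation \eqref{product}, Proposition~\ref{two} and $r-2$ applications of Lemma~\ref{tame} give
\begin{equation}\label{equiv}
\delta(\PP(V))\ \ge\ (p_1^{e_1}-1)+(p_2^{e_2}-1)+(r-2).
\end{equation}

\subsection{Passing to generic Brauer classes}

The next lemma is a form of the standard principle that canonical dimension is largest at a generic torsor. We prove the version we need.

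\begin{lemma}\label{generic}
Let $\widetilde H$ be a linear algebraic group over $k$ containing $\GL_h$, such that the center $\Gm$ of $\GL_h$ is central in $\widetilde H$. Let $H=\widetilde H/\Gm$ act generically freely on a smooth irreducible quasi-projective variety $R$, and suppose that $\PGL_h$ fixes a point of $R$. Let $\alpha\in\Br(k(R)^H)$ be the obstruction to lifting the generic $H$-torsor to $\widetilde H$. Then $\cd(\alpha)\ge\cd(\PGL_h)$.
\end{lemma}

\begin{proof}
Let $A$ be a central simple algebra of degree $h$ over $F\supset k$, with $\PGL_h$-torsor $T$. The twist $S={}^T\!R$ is smooth and geometrically integral, and the fixed point gives it an $F$-point. The torsor $T\times_kR\to S$ is the pullback of $T$, and the projection $T\times_kR\to R$ is dominant and equivariant. We obtain an embedding $k(R)^H\subset F(S)$ under which the generic $H$-torsor becomes the torsor induced from $T_{F(S)}$. Hence $\alpha_{F(S)}=[A_{F(S)}]$, and $\cd(\alpha)\ge\cd(A_{F(S)})$.

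Put $X=\SB(A)$. A regular system of parameters at the $F$-point of $S$ defines a lexicographic valuation on $F(S\times X)$. It is trivial on $F(X)$ and has residue field $F(X)$. Its restriction to $F(S)$ has residue field $F$. If a field $F(S)\subset E\subset F(S\times X)$ splits $A$, then so does $\ov E\subset F(X)$, by (V2). By (V1), $\trdeg_{F(S)}E\ge\trdeg_F\ov E\ge\cd(A)$. Thus $\cd(A_{F(S)})\ge\cd(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In (i) and (ii) we may assume that $k$ is algebraically closed, since field extension does not increase canonical dimension.

Case (ii) of \eqref{bound} follows from \eqref{delta} and \eqref{equiv} with $\mm=(n)$. In particular, the same lower bound holds for $\cd(\PGL_n)$.

The universal division algebra corresponds to the generic torsor for the conjugation action of $\PGL_n$ on pairs (or longer tuples) of matrices. The origin is a fixed point. So case (i) follows from Lemma~\ref{generic}.

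In case (iii), let $F$ be the center of $D$, and let $k$ be its residue field. Since $F$ is henselian of residue characteristic $0$, we may lift $k$ to a subfield of $\OO_F$. Every finite Galois extension of $F$ is tame and totally ramified, hence abelian. As $F$ contains all roots of unity, the class of $D$ comes from $H^2(\Gamma,k^\times)$ for some finite Galois extension $F'/F$ with abelian group $\Gamma$.

Choose an irreducible projective representation $V$ of $\Gamma$ with this class. The twist of $\End(V)$ by $F'/F$ is Brauer equivalent to $D$, so $n$ divides $\dim V$. The valuation extends uniquely to $F'$, with residue field $k$. By Lemma~\ref{twist}, $\cd(D)=\delta(\PP(V))$. The right side of \eqref{equiv}, with $p_1$ and $p_2$ fixed, does not decrease when $n$ is replaced by a multiple. This proves \eqref{bound} in case (iii).

Finally, let $n>1$ be admissible. If $n$ is a prime power, apply (K). Otherwise either $r=2$, or $r=3$ and we may order the primes so that $p_3^{e_3}=2$. In both cases the right side of \eqref{bound} equals the upper bound $c(n)$.
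\end{proof}

\section{Proof of Theorem \ref{B}}

Take $k=\C$, and let $Z$ be the center of $Q$. Since $Z$ is cyclic, $Q$ has a unique minimal normal subgroup. So every faithful representation of $Q$ has a faithful irreducible constituent $V$. For any such $V$, the group $Q/Z\subset\PGL(V)$ is abelian and irreducible. It is therefore some $\Gamma(\mm)$, and $m:=\dim V=|Q/Z|^{1/2}$. By (KM), $\ed_\C(Q)=m$.

\smallskip
\emph{Upper bound.} By (KM), $P$ has a faithful representation $W_0$ of dimension $\ed_\C(P)$. Let $\Gm$ act on $W_0\oplus V$ by
\[
t\cdot(w,v)=(t^{|P|}w,\ t^{|Q|}v).
\]
This commutes with $P\times Q$. Suppose that $g\in P\times Q$ acts trivially on $\C(W_0\oplus V)^{\Gm}$. Rational invariants separate general orbits, so for general $(w,v)$ there is a $t$ with $g(w,v)=t\cdot(w,v)$. Then $t^{|P|^2}=t^{|Q|^2}=1$, so $t=1$ and $g=1$. The field of invariants is thus a faithful subfield, of transcendence degree $\ed_\C(P)+m-1$.

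\smallskip
\emph{Lower bound.} Extend the $q$-adic valuation to $\C$. Apply Proposition~\ref{wild} to $k_1=\C$ and $\mm$, obtaining $F$, $K$ and $A$. Let $T$ be a $Q/Z$-torsor over $F$ that twists $\End(V)$ into $A$. The group $Z$ acts on $V$ by scalars, and $H^2(E,Z)\to\Br(E)$ is injective for every $E/F$, by Hilbert's Theorem 90. So $T_E$ lifts to a $Q$-torsor if and only if $E$ splits $A$. In particular, $T_K$ lifts to a $Q$-torsor $\tau$.

Let $W$ be the regular representation of $P$. Give $\Omega=K(W)$ the Gauss valuation in the permutation coordinates. It is $P$-invariant, has the same value group as $\C$, and has residue field $\ov K(W)$. Put $\Omega_0=\Omega^P$. The pair $(\Spec\Omega,\tau_{\Omega_0})$ defines a $P\times Q$-torsor over $\Omega_0$. It descends to a subfield $E_0\subset\Omega_0$ with $\trdeg_\C E_0\le\ed_\C(P\times Q)$.

Let $E_1$ be the algebraic closure of $F\cdot E_0$ in $\Omega_0$. The descended $P$-torsor over $E_1$ is $\Spec E$ for a $P$-stable subfield $E\subset\Omega$. The group $P$ acts faithfully on $E$, and
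\begin{equation}\label{edE}
\trdeg_FE=\trdeg_FE_1\le\ed_\C(P\times Q).
\end{equation}
Let $\tau_1$ be the descended $Q$-torsor over $E_1$. The torsors $\tau_1/Z$ and $T_{E_1}$ become isomorphic over $\Omega_0$. Their scheme of isomorphisms is finite, and $E_1$ is algebraically closed in $\Omega_0$, so they are isomorphic over $E_1$. Hence $E_1$ splits $A$, and so does $E$.

Next, $P$ acts faithfully on $\ov E$. Indeed, let $g\in P$ have order $p$. By Kummer theory there is an $f\in E^\times$ with $gf=\zeta_pf$. After multiplying by a complex constant, we may assume that $f$ is a unit. Since $p\ne q$, we get $g\ov f=\ov\zeta_p\ov f\ne\ov f$.

Thus $\ov E\cdot\ov K$ is a faithful $P$-stable subfield of $\ov K(W)$, and
\[
\trdeg_{\ov K}(\ov E\cdot\ov K)\ \ge\ \ed_{\ov K}(P)\ =\ \ed_\C(P).
\]
The equality follows from (KM): the field $\ov K$ contains an algebraic closure of $\mathbb F_q$ and $q\nmid|P|$, so representations of $P$ over $\ov K$ and over $\C$ correspond, with the same dimensions and kernels. Combining this with \eqref{key} and \eqref{edE} gives
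\[
\ed_\C(P\times Q)\ \ge\ (m-1)+\ed_\C(P).
\]
This proves Theorem~\ref{B}.\qed

\section{Proof of Corollary \ref{Cor}}

The stated values were proved unconditionally to be upper bounds in \cite[\S7]{BDH} and \cite[Theorem 1.1]{S20}. We prove the lower bounds.

In the setting of Lemma~\ref{generic}, put $M=k(R)^H$. The generic gerbe of the stack $[R/\widetilde H]$ is the $\Gm$-gerbe over $M$ with class $\alpha$. It has an object over the function field of a Severi--Brauer variety of $\alpha$. Every field of definition of this object contains $M$ and splits $\alpha$. By Lemma~\ref{generic} and Theorem~\ref{A}, this generic object has essential dimension at least
\[
\trdeg_kM+\cd(\alpha)\ \ge\ \trdeg_kM+c(h).
\]

For (a), tensor by a line bundle to make $d$ large, and put $N=d+r(1-g)$. Let $R$ be the open subset of the Quot scheme that parametrizes semistable quotients $\OO_C^N\to\mathcal E$ of rank $r$ and degree $d$ inducing an isomorphism on $H^0$. It is smooth and irreducible, and $[R/\GL_N]$ is the stack of semistable bundles. The group $\PGL_N$ acts freely on the nonempty stable locus, with quotient of dimension $(g-1)r^2+1$. Let $\mathcal E_0$ be a stable bundle of rank $r/h$ and degree $d/h$. A point of $R$ representing $\mathcal E_0^{\oplus h}$ is fixed by $\GL_h\subset\GL_N$. So the inequality above applies.

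For (b), let $R$ be the space of representations of dimension vector $\beta$, and let $\widetilde H=\prod_i\GL_{\beta_i}$. Since $\beta$ is a Schur root, $H$ acts generically freely, and $\trdeg_kM=1-\langle\beta,\beta\rangle$. The group $\GL_h$ embeds block-diagonally in $\widetilde H$ and fixes the origin. The same inequality applies.\qed

\end{document}
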